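\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\0}{\Omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The symmetry problem with surface tension]{The symmetry problem for periodic water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

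\begin{abstract}
We decide whether a periodic water wave with one crest and one trough per period, and without stagnation points, must be symmetric when surface tension is present.
For pure capillary waves the answer is yes, for every amplitude and every bounded vorticity.
We first use the flow force to show that exactly one inflection point lies between a crest and a trough, and then apply the method of moving planes in the plane of the flow angle and the pressure.
For capillary-gravity waves the answer is no.
For all positive values of gravity and surface tension we construct asymmetric waves, with real-analytic vorticity, whose streamlines have one crest and one trough per period.
Thus gravity alone and surface tension alone each enforce symmetry, but their combination does not.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

The subject of this paper is the shape of periodic waves that travel over a rotational flow of finite depth under the influence of surface tension.
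Short waves raised by the wind are of this kind: capillarity is one of their restoring forces, and the water beneath them is strongly sheared.
The classical constructions of such waves are carried out in spaces of even functions.
It is therefore important to know whether symmetry is a consequence of the equations or only a convenient assumption.

Without surface tension there is a well-known answer.
A gravity wave without stagnation points whose profile is monotone between one crest and one trough per period is symmetric, whatever the vorticity.
This theory goes back to Garabedian \cite{Ga65} and was developed by Okamoto and Sh\=oji \cite{OS01}, Constantin and Escher \cite{CE04}, and Constantin, Ehrnstr\"om, and Wahl\'en \cite{CEW07}; see also \cite{Con11, Ma14}.
The modern proofs compare the wave with its mirror image, following Alexandrov and Serrin \cite{Se71}.
They break down when surface tension is added, because the curvature enters the boundary condition with the wrong sign for Hopf's lemma.
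Rotational waves with surface tension were constructed by Wahl\'en \cite{W06a, W06b} and, for discontinuous vorticity, by A.-V. and B.-V. Matioc \cite{MM14}; see also \cite{MaMa14}.
The authors of \cite{MM14} proved that the streamlines are real-analytic, recorded the symmetry problem with capillary effects as open, and suggested that their regularity theorem might help to solve it.

Irrotational pure capillary waves are special: there are explicit families \cite{Cr57, Ki76} and a conditional uniqueness theorem \cite{Ok05}, all based on complex analysis.
Asymmetric capillary-gravity waves with several peaks per period have been computed numerically \cite{Zu87, GWV17}.
M{\ae}hlen and Seth \cite{MS24} proved that asymmetric waves exist for the capillary-gravity Whitham equation, and Seth \cite{Se24} turned their method into a general criterion.
For the Euler equations, Kozlov and Lokharu \cite{KL19} found non-symmetric gravity waves with critical layers, and Wang, Yan, and Zhou \cite{WYZ26} recently constructed asymmetric periodic waves, with or without surface tension, that carry three concentrated vortices.
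The latter paper also reports work in progress by Buffoni, Dahne, Ehrnstr\"om, and Seth on resonances of high order.
The flows in \cite{KL19, WYZ26} violate the condition of no stagnation, so they do not show whether the symmetry theorem survives surface tension.

Our first goal is to prove that it does survive for pure capillary waves, with no restriction on the amplitude or on the bounded vorticity.
The idea is to reflect the wave in the hodograph plane of the flow angle $\theta$ and the pressure $P$.
In the absence of gravity the equation in the fluid and the boundary condition on the surface are invariant under rotations, hence under all the reflections $\theta\mapsto2\lambda-\theta$.
Moreover, the curvature condition becomes a condition of first order, as in Serrin's overdetermined problem.
To use this we must know that the map $(\theta,P)$ is one-to-one.
We deduce this from a property of all non-laminar pure capillary waves without stagnation: between a crest and the next trough there is exactly one inflection point.
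The elliptic equation for $\theta$ is the one exploited by Hamel and Nadirashvili \cite{HN17}, and our auxiliary functions are related to the flow force flux function of Kozlov, Lokharu, and Wheeler \cite{KLW21}.
The regularity theorem of \cite{MM14} is what allows us to treat discontinuous vorticity.

Our second goal is to show that the symmetry theorem is false whenever both forces act.
We use a resonance of the wave numbers $1$ and $3$.
As in \cite{MS24, Se24}, asymmetric solutions appear when the coefficient that couples the phases of the two modes changes sign.
The new point is to find unidirectional currents for which this happens.
We obtain them from three thin layers that behave like two springs and a string.

The paper is organized as follows.
Section \ref{Sec:2} contains the model and the main results, Theorems \ref{MT1} and \ref{MT2}.
In Section \ref{Sec:3} we rewrite the pure capillary problem in terms of $\theta$ and $P$, and in Section \ref{Sec:4} we study the inflection points.
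Theorem \ref{MT1} is proved in Section \ref{Sec:5}.
Section \ref{Sec:6}, which is independent of Sections \ref{Sec:3}--\ref{Sec:5}, is devoted to Theorem \ref{MT2}.

\section{The mathematical model and the main results}\label{Sec:2}

\paragraph{\bf The mathematical model}
We consider two-dimensional waves on an inviscid fluid of unit density, in the frame in which the flow is steady.
The bed is the line $y=0$, the gravitational acceleration is $g\geq0$, and the coefficient of surface tension is $\sigma>0$.
A change of the length scale multiplies $g$ and $\sigma$ by positive constants, so we may take the period to be $2\pi$. We write $\s:=\R/2\pi\mathbb Z$.

We assume that there is no stagnation, in the usual sense that the horizontal velocity does not vanish in the closed fluid domain.
Since the flow can be reversed, we take this velocity to be positive.
The velocity field is then $(p_y,-p_x)$, where the stream function $p$ increases from a value $p_0<0$ on the bed to $0$ on the surface.
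Let $y=h(q,p)$, with $q=x$, be the streamline with label $p$, and set $\0:=\s\times(p_0,0)$.
The Euler equations and their boundary conditions are equivalent, cf. \cite{Con11, MM14}, to
\begin{equation}\label{PB}
\left\{
\begin{aligned}
\Big(\frac{h_q}{h_p}\Big)_q-\Big(\Gamma(p)+\frac{1+h_q^2}{2h_p^2}\Big)_p&=0&&\text{in $\0$},\\
\frac{1+h_q^2}{h_p^2}+2gh-2\sigma\frac{h_{qq}}{(1+h_q^2)^{3/2}}&=Q&&\text{on $p=0$},\\
h&=0&&\text{on $p=p_0$},
\end{aligned}
\right.
\qquad\qquad\min_{\ov\0}h_p>0.
\end{equation}
Here $Q$ is a constant, $\Gamma(p):=\int_0^p\gamma$, and $\gamma\in L_\infty((p_0,0))$ is the vorticity function.

\begin{defn}
A {\em solution} is a function $h\in W^2_\infty(\0)$, with $h(\cdot,0)\in C^2(\s)$, that satisfies \eqref{PB}. It is {\em laminar} if $h_q\equiv0$.
It is {\em single-crested} if the profile $h(\cdot,0)$ is not constant and $\s$ is the union of two arcs on each of which the profile is monotone.
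\end{defn}

Our main results are the following two theorems.

\begin{thm}[Symmetry of pure capillary waves]\label{MT1}
Let $g=0$, $\sigma>0$, and $\gamma\in L_\infty((p_0,0))$.
Every single-crested solution $h$ of \eqref{PB} is symmetric: if the crest lies at $q=0$, then
\[h(-q,p)=h(q,p)\qquad\text{for all $(q,p)\in\ov\0$.}\]
Moreover, the curvature of the profile is strictly monotone between the crest and the trough.
\end{thm}

\begin{thm}[Asymmetric capillary-gravity waves]\label{MT2}
Let $g,\sigma,d>0$, $\beta\in(0,1/10]$, and $\vartheta\in\R\setminus\pi\mathbb Z$ be given.
For every sufficiently small $\e>0$ there are constants $p_0<0$ and $Q$, a real-analytic function $\gamma$ on $[p_0,0]$, and a classical solution $h$ of \eqref{PB} such that
\begin{itemize}
\item[$(i)$] $h(q,0)=d+\e\big(\cos q+\beta\cos(3q+\vartheta)\big)+O(\e^2)$ in $C^3(\s)$;
\item[$(ii)$] for every $p\in(p_0,0]$ the function $h(\cdot,p)$ has exactly two critical points on $\s$, and both are nondegenerate;
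\item[$(iii)$] the profile $h(\cdot,0)$ is not symmetric about any vertical line.
\end{itemize}
\end{thm}

Together with the result of \cite{CEW07} for $\sigma=0$, these theorems show that the symmetry theorem for single-crested rotational waves holds when exactly one of $g$ and $\sigma$ is positive, and fails when both are.
No condition on $g$, $\sigma$, the depth, and the wavelength can restore it.

\begin{rem}
The vorticity functions in Theorem \ref{MT2} depend on $\e$. They belong to a fixed compact three-parameter family and describe strongly sheared currents.
We do not decide whether single-crested capillary-gravity waves must be symmetric when the vorticity is prescribed, for instance when $\gamma=0$.
\end{rem}

We shall use the following part of \cite[Theorem 5.1, Corollary 5.2, and Remark 5.3]{MM14}.

\begin{thm}[\cite{MM14}]\label{T:R}
Let $g\geq0$, $\sigma>0$, $\alpha\in(0,1)$, and let $h$ be a solution of \eqref{PB}.
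Then $\p_q^jh\in C^{1+\alpha}(\ov\0)$ for all $j\geq0$, and $h(\cdot,p)$ is real-analytic for every $p\in[p_0,0]$.
\end{thm}

\section{A formulation in terms of the flow angle and the pressure}\label{Sec:3}

In Sections \ref{Sec:3}--\ref{Sec:5} we assume that $g=0$ and that $h$ is a non-laminar solution.
The flow angle, the speed, and the pressure relative to the atmosphere are
\[
\theta:=\arctan h_q,\qquad V:=\frac{\sqrt{1+h_q^2}}{h_p},\qquad P:=\frac Q2-\Gamma-\frac{V^2}2.
\]
We regard functions on $\ov\0$ also as functions on the closed fluid domain, through $(x,y)=(q,h(q,p))$.
The derivatives in the unit tangent and the upward unit normal direction of the streamlines are
\[\p_s=\cos\theta\,\p_q,\qquad\p_n=-\sin\theta\,\p_q+V\p_p.\]
In particular, $\theta_s$ is the curvature of the streamlines. We write $C^{1,1}$ for the functions with Lipschitz continuous gradient.

\begin{lemma}\label{L:1}
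The functions $\theta$ and $P$ belong to $C^{1,1}(\ov\0)$ and satisfy
\begin{equation}\label{CR}
P_s=V^2\theta_n,\qquad P_n=-V^2\theta_s,
\end{equation}
as well as $\theta=0$ on the bed and $P=-\sigma\theta_s$ on the surface.
Moreover, $a:=\sqrt{Q-2\Gamma}$ is a positive Lipschitz function on $[p_0,0]$, and
\begin{equation}\label{V}
V^2=a(p)^2-2P.
\end{equation}
\end{lemma}

\begin{proof}
The boundary conditions are those in \eqref{PB}, and the first equation of \eqref{PB} reads
\begin{equation}\label{Pp}
P_p=-(h_q/h_p)_q=-(V\sin\theta)_q.
\end{equation}
By Theorem \ref{T:R} and \eqref{Pp}, both $P$ and $P_q$ belong to $C^1(\ov\0)$.
Differentiating $h_p=(1+h_q^2)^{1/2}(Q-2\Gamma-2P)^{-1/2}$ with respect to $q$, we see that $h_{pq}$ is Lipschitz continuous. Hence so are $\nabla\theta$ and $\nabla P$.

Since $P_q=-VV_q$, equation \eqref{Pp} gives the second relation in \eqref{CR}.
The identity $(\tan\theta)_p=(1/(V\cos\theta))_q$ gives $V\theta_n=-V_s$, which is the first.

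Finally, by \eqref{Pp} the integral $\int_\s P\,dq$ does not depend on $p$. It vanishes for $p=0$, where $P=-\sigma(\sin\theta)_q$.
Thus $P$ has a zero on every streamline, and at this zero $Q-2\Gamma=V^2>0$.
\end{proof}

The next lemma says that, up to the boundary, the map $(P,\theta)$ behaves like a holomorphic function.

\begin{lemma}\label{L:2}
The functions $\theta$ and $P$ have $C^{1,1}$ extensions to a neighborhood of the closed fluid domain, with $\theta$ odd and $P$ even across the bed, which have the following property.
Let $z_0=x_0+iy_0$ be a point of the closed fluid domain, denote by $\theta_0,P_0,V_0$ the values at $z_0$, and put $\zeta:=e^{-i\theta_0}(x+iy-z_0)$.
Then there are an integer $k\geq1$, a constant $c\in\C\setminus\{0\}$, and a local $C^1$ diffeomorphism $\chi(\zeta)=\zeta+o(|\zeta|)$ such that, near $z_0$,
\begin{equation}\label{NF}
(P-P_0)+iV_0^2(\theta-\theta_0)=c\,\chi(\zeta)^k.
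\end{equation}
\end{lemma}

\begin{proof}
In Cartesian coordinates \eqref{CR} reads
\begin{equation}\label{CR2}
P_x=V^2\theta_y,\qquad P_y=-V^2\theta_x.
\end{equation}
Below the bed we extend $\theta$ as an odd function of $y$, and $P$ and $V$ as even functions.
The surface is a real-analytic curve, and on it $\theta$ and $V=(Q+2\sigma\theta_s)^{1/2}$ are real-analytic.
Hence the restriction of $\log V-i\theta$ to the surface has a holomorphic extension. We use it to define $V$, $\theta$, and $P:=(Q-V^2)/2$ above the surface.
The extended functions are continuous and satisfy \eqref{CR2} on both sides of the bed and of the surface.
By \eqref{CR2} the tangential derivatives determine the normal ones. Therefore $\theta,P\in C^{1,1}$, and $V$ is positive and Lipschitz continuous, in a neighborhood of the closed fluid domain.

It follows that $\operatorname{div}(V^2\nabla\theta)=0$ almost everywhere, so that $|\p_{\bar\zeta}\theta_\zeta|\leq C|\theta_\zeta|$.
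By the similarity principle \cite{Ve62}, $\theta_\zeta$ is locally the product of a holomorphic function and a continuous function without zeros.
Since $\theta$ is not constant, we obtain $\theta_\zeta=c'\zeta^{k-1}(1+o(1))$ with some $k\geq1$ and $c'\neq0$.

Let $f$ be the left-hand side of \eqref{NF}. By \eqref{CR2} we have $P_\zeta=iV^2\theta_\zeta$, whence
\[
f_\zeta=i(V^2+V_0^2)\theta_\zeta=kc\,\zeta^{k-1}(1+o(1)),\qquad f_{\bar\zeta}=i(V_0^2-V^2)\theta_{\bar\zeta}=O(|\zeta|^k),
\]
with $c\neq0$. Thus $R:=f/(c\zeta^k)$ satisfies $R\to1$ and $|\zeta||\nabla R|\to0$ as $\zeta\to0$, and $\chi:=\zeta R^{1/k}$ has the stated properties.
\end{proof}

We record two consequences of \eqref{NF}.
\begin{itemize}
\item[(a)] The extended map $(P,\theta)$ is open at $z_0$ and has local degree $k\geq1$. Its differential at $z_0$ is invertible exactly when $k=1$.
\item[(b)] Every short segment in the $(P,\theta)$-plane that starts at $(P_0,\theta_0)$ is the one-to-one image of $k$ arcs of class $C^1$ that start at $z_0$.
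\end{itemize}
By (a), the extended function $P$ has no local maximum in the closed fluid domain. Hence $\max_qP(q,p)$ is a non-decreasing function of $p$, and \eqref{V} yields
\begin{equation}\label{pos}
a(r)^2-2P(q,p)\geq\min_{\ov\0}V^2>0\qquad\text{for all $(q,p)\in\ov\0$ and $r\in[p,0]$.}
\end{equation}

\section{The inflection points of pure capillary waves}\label{Sec:4}

The result of this section holds for any number of crests per period.

\begin{prop}\label{P:1}
At every point of the surface where $\theta_s=0$ we have $\theta\,\theta_{ss}<0$.
Consequently, the critical points of the profile are nondegenerate, and between two consecutive ones the curvature has exactly one zero.
\end{prop}

The proof relies on the flow force function
\[S(q,p):=\int_{p_0}^p\Big(Ph_p+\frac1{h_p}\Big)(q,r)\,dr.\]
The definition of $P$ and \eqref{Pp} give $(Ph_p+1/h_p)_q=(Ph_q)_p$. Since $h_q=0$ on the bed, we get $S_q=Ph_q$, that is,
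\begin{equation}\label{dS}
dS=P\,dy+V\cos\theta\,dp.
\end{equation}
Along the surface $dS=-\sigma\sin\theta\,d\theta$, so that $S=S_0+\sigma\cos\theta$ there, with a constant $S_0$. We set
\[
m(p):=\sigma-\int_p^0a(r)\,dr,\qquad\Psi:=S-S_0-m+\max\{m,0\}(1-\cos\theta).
\]
The function $m$ is increasing, with $m'=a$ and $m(0)=\sigma$. The function $\Psi$ is continuous on $\ov\0$ and vanishes on the surface.
In the region $m>0$ we have $\Psi=S-S_0-m\cos\theta$. As $V=a$ wherever $P=0$, we infer from \eqref{dS} that
\begin{equation}\label{dPsi}
d\Psi=m\sin\theta\,d\theta\qquad\text{at all points where $P=0$ and $m>0$.}
\end{equation}

\begin{lemma}\label{L:3}
We have $\Psi\leq0$ on the set $\{\theta=0\}\subset\ov\0$.
\end{lemma}

\begin{proof}
Let $v(r,P):=\sqrt{a(r)^2-2P}$. By \eqref{pos}, the function
\[
\Phi:=S-S_0-\sigma+\int_p^0\Big(v(r,P)+\frac P{v(r,P)}\Big)dr,\qquad P=P(q,p),
\]
is well defined and belongs to $C^1(\ov\0)$.
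Since $v+P/v=(a^2+v^2)/(2v)\geq a$, we have $\Psi\leq\Phi$ on $\{\theta=0\}$.
Furthermore, $\Phi=0$ at the points of this set that lie on the surface.

Where $\theta=0$ we have $S_q=0$ and $S_p=V+P/V$. Using $\p_P(v+P/v)=P/v^3$ and $v(p,P)=V$, we obtain
\begin{equation}\label{dPhi}
d\Phi=\Big(\int_p^0\frac{dr}{v(r,P)^3}\Big)P\,dP\qquad\text{at all points where $\theta=0$.}
\end{equation}
Suppose that the maximum of $\Phi$ over the compact set $\{\theta=0\}$ is attained at a point with $p<0$.
By (b), an arc starts at this point along which $\theta=0$ and $|P|$ is strictly increasing.
If the point lies on the bed, we replace $y$ by $|y|$ and get a Lipschitz arc in the closed fluid domain with the same properties.
By \eqref{dPhi}, $\Phi$ increases strictly along the arc, which is impossible. Hence the maximum is $0$.
\end{proof}

\begin{lemma}\label{L:4}
We have $\Psi\leq0$ on the set $\{P=0\}\subset\ov\0$.
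\end{lemma}

\begin{proof}
Suppose that the maximum of $\Psi$ over the compact set $A:=\{P=0\}\cup\{m\leq0\}$ is positive, and let it be attained at $X$.
Then $X$ does not lie on the surface, and $\theta(X)\neq0$ by Lemma \ref{L:3}. In particular, $X\in\0$.

If $m>0$ at $X$, then $P(X)=0$. By (b), an arc starts at $X$ along which $P=0$ and $|\theta|$ is strictly increasing.
By \eqref{dPsi}, $\Psi$ increases along this arc, a contradiction.

If $m\leq0$ at $X$, then the streamline through $X$ and all points below it belong to $A$, and on this set $\Psi=S-S_0-m$.
Hence $0=\Psi_q=P\tan\theta$ at $X$, so that $P(X)=0$.
The derivative from below at $X$ is therefore $\Psi_p=a(\cos\theta-1)<0$. Thus $\Psi$ is larger just below $X$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:1}]
Let $z_0$ be a point of the surface where $\theta_s=0$, so that $P_0=0$, and consider \eqref{NF}.
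If $s$ denotes arclength along the surface, measured from $z_0$, then
\[P=(\re c)s^k+o(s^k),\qquad V_0^2(\theta-\theta_0)=(\im c)s^k+o(s^k).\]
The condition $\sigma\theta_s=-P$ gives $\theta-\theta_0=O(|s|^{k+1})$, so $c$ is real.
Therefore $P=0$ on each of the arcs
\[\arg\chi=-\frac{(2j+1)\pi}{2k},\qquad j=0,\dots,k-1.\]
These arcs enter the fluid transversally to the surface, and on the $j$-th one
\[V_0^2(\theta-\theta_0)=(-1)^{j+1}c\,|\chi|^k.\]
We know that $\Psi(z_0)=0$, that $\Psi\leq0$ on the arcs, and that $m>0$ near $z_0$.
By \eqref{dPsi}, $|\theta|$ must decrease along each of the arcs.
This is possible only if $k=1$ and $c\,\theta_0>0$. Since then $c=P_s(z_0)=-\sigma\theta_{ss}(z_0)$, the first claim follows.

In particular, the zeros of $\theta$ on the surface are simple. Between two consecutive zeros every critical point of $|\theta|$ is a strict local maximum, so there is exactly one.
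\end{proof}

\section{Symmetry of pure capillary waves}\label{Sec:5}

From now on $h$ is also single-crested.
\smallskip

\paragraph{\bf The hodograph domain}
Let $\cH:=(\theta,P):\ov\0\to\R^2$.
By Proposition \ref{P:1}, the restriction of $\theta$ to the surface has exactly two zeros and exactly two critical points, namely a nondegenerate maximum $\theta_+>0$ and a nondegenerate minimum $\theta_-<0$.
Since $P=-\sigma\theta_s$, the map $\cH$ sends the surface one-to-one onto a regular analytic Jordan curve $\Sigma$. This curve bounds a domain
\[D=\{(\theta,P):\ \theta_-<\theta<\theta_+,\ P_-(\theta)<P<P_+(\theta)\},\qquad P_-<0<P_+.\]
The bed is mapped onto a compact segment $I$ of the line $\theta=0$.

\begin{lemma}\label{L:5}
We have $I\subset D$, and there is a continuous function $u:\ov D\to[p_0,0]$ with $p=u\circ\cH$.
It satisfies $u=0$ on $\Sigma$, $u=p_0$ on $I$, and $p_0<u<0$ in $D\setminus I$.
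On $\ov D\setminus I$ it is locally of class $C^{1,1}$ and $\nabla u\neq0$.
\end{lemma}

\begin{proof}
The image of the bed has winding number zero about every point outside $I$.
By (a) and the theory of the Brouwer degree, a point outside $\Sigma\cup I$ has exactly one preimage in $\0$, counted with the multiplicity $k$, if it lies in $D$, and none otherwise.
The set $\cH(\0)$ is open and contained in $\ov D\cup I$, hence in $D$.
If two points of $\0$ had the same image, or if $k\geq2$ at a point of $\0$, then an open set of values would be taken at least twice.
So $\cH$ is injective in $\0$, with invertible differential, and $\cH(\ov\0)=\ov D$.

If a point of $\0$ and a point of the bed had the same image, then by openness at the first point $\cH$ would not be injective in $\0$. Thus $\cH(\0)=D\setminus I$.
Suppose next that a point of the bed is mapped to $(0,P_+(0))$.
By (a) and the parity of the extension, $\cH$ then takes a value $(0,P)$ with $P>P_+(0)$ on $\ov\0$, which is impossible.
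The point $(0,P_-(0))$ is excluded in the same way, so $I\subset D$.

Hence $p$ is constant on the fibers of the continuous surjection $\cH:\ov\0\to\ov D$, and $u$ is well defined and continuous.
By \eqref{CR} the Jacobian of $\cH$ with respect to $(x,y)$ is $-V^2|\nabla\theta|^2$. It does not vanish on the surface, because $\theta_s$ and $P_s$ have no common zero there.
The last claim now follows from the inverse function theorem and Lemma \ref{L:1}.
\end{proof}

We extend $u$ by $0$ outside $\ov D$; derivatives on $\Sigma$ are always taken from within $D$. On $\Sigma$ the vector $\nabla u$ is an outward normal.

Because $\gamma$ may be discontinuous, we keep $p$ as an independent variable.
Near a point where $u_P\neq0$ we write the level curves $u=p$ as graphs $P=\Pi(\theta,p)$.
Near a point where $u_\theta\neq0$ we write them as $\theta=\Theta(P,p)$.
The functions $\Pi$ and $\Theta$ are of class $C^{1,1}$, and $\Pi_p\neq0$, $\Theta_p\neq0$.

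\begin{lemma}\label{L:6}
With $V=\sqrt{a(p)^2-2\Pi}$, we have
\begin{equation}\label{Pi}
\Big(\frac{\Pi_\theta}{V^3}\Big)_\theta-\Big(\frac{V+V^{-3}\Pi_\theta^2}{\Pi_p}\Big)_p+\frac1V=0\quad\text{a.e.},\qquad
\sigma\Pi_p=\Pi\,(V+V^{-3}\Pi_\theta^2)\quad\text{on $p=0$.}
\end{equation}
With $V=\sqrt{a(p)^2-2P}$, we have
\begin{equation}\label{Th}
(V\Theta_P)_P-\Big(\frac{V^{-3}+V\Theta_P^2}{\Theta_p}\Big)_p-\frac{\Theta_P}V=0\quad\text{a.e.},
\end{equation}
and near either of the points $(\theta_\pm,0)$ the function $\Theta$ satisfies
\begin{equation}\label{tip}
\Theta_p(0,0)\,\Theta_{PP}(0,0)=-\frac1{\sigma a(0)^3}.
\end{equation}
\end{lemma}

\begin{proof}
The form $\tau:=\cos\theta\,dx+\sin\theta\,dy$ satisfies $d\tau=V^{-1}d\theta\wedge dp$, because $-\sin\theta\,dx+\cos\theta\,dy=V^{-1}dp$. By \eqref{CR},
\[d\theta=\theta_s\,\tau+V^{-1}\theta_n\,dp,\qquad dP=V^2\theta_n\,\tau-V\theta_s\,dp.\]
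Inserting this into $dP=\Pi_\theta\,d\theta+\Pi_p\,dp$, we find $\theta_n=V^{-2}\Pi_\theta\theta_s$ and
\[
\theta_s=-\frac{\Pi_p}{V+V^{-3}\Pi_\theta^2},\qquad\tau=-\frac{V+V^{-3}\Pi_\theta^2}{\Pi_p}\,d\theta-\frac{\Pi_\theta}{V^3}\,dp.
\]
The formula for $d\tau$ and the condition $P=-\sigma\theta_s$ give \eqref{Pi}.
Similarly, $d\theta=\Theta_P\,dP+\Theta_p\,dp$ leads to $\theta_s=V^2\Theta_P\theta_n$ and
\[
\theta_n=\frac{V\Theta_p}{1+V^4\Theta_P^2},\qquad\tau=\frac{V^{-3}+V\Theta_P^2}{\Theta_p}\,dP+V\Theta_P\,dp,
\]
which gives \eqref{Th}. On $p=0$ we get $P(1+V^4\Theta_P^2)+\sigma V^3\Theta_P\Theta_p=0$.
Here $\Theta(\cdot,0)$ is analytic and $\Theta_P(0,0)=0$. Dividing by $P$ and letting $P\to0$ we obtain \eqref{tip}.
\end{proof}

For every $\lambda\in\R$, the relations \eqref{Pi} are also satisfied by $\Pi(2\lambda-\theta,p)$, and \eqref{Th}, \eqref{tip} by $2\lambda-\Theta$.
\smallskip

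\paragraph{\bf Maximum principles}
The differential equations in \eqref{Pi} and \eqref{Th} are elliptic: the determinants of their principal parts are $V^{-2}\Pi_p^{-2}$ and $V^{-2}\Theta_p^{-2}$.
In non-divergence form their coefficients are smooth functions of $a(p)$, $a'(p)$, $P$, and the gradient of the unknown.
Consider two $C^{1,1}$ solutions of one of these equations whose $p$-derivatives have the same sign. Their difference $W$ satisfies locally
\begin{equation}\label{lin}
a^{ij}\p_{ij}W+b^i\p_iW+b^0W=0\qquad\text{a.e.},
\end{equation}
where the coefficients are bounded and $(a^{ij})$ is uniformly positive definite.
Non-negative $C^{1,1}$ solutions of \eqref{lin} obey the strong maximum principle \cite[Theorem 9.6]{GT01} and Hopf's boundary point lemma, whatever the sign of $b^0$.
(For the latter, use \cite[Theorem 9.1]{GT01} in the proof of \cite[Lemma 3.4]{GT01}.)
The following lemma replaces Serrin's corner lemma, which requires more regularity.

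\begin{lemma}\label{L:7}
Let $R:=(0,\delta_0)\times(-\delta_0,0)$, with coordinates $(t,p)$, and let $W\in C^{1,1}(\ov R)$ solve \eqref{lin} in $R$.
Assume that $W=0$ for $t=0$, that $W>0$ on the rest of $\ov R$, and that
\[W_p=bW_t+b'W\quad\text{on $p=0$},\qquad\text{where }|b|\leq Ct\text{ and }|b'|\leq C.\]
Then $W_t(0,0)>0$.
\end{lemma}

\begin{proof}
We may assume that $C>0$ also bounds $|b^0|$. Put $\cL:=a^{ij}\p_{ij}+b^i\p_i-C$ and $\cB:=\p_p-b\,\p_t+C$. Then $\cL W\leq0$ in $R$ and $\cB W\geq0$ on $p=0$.
Let $v:=(t+Mt^2)e^{-Np}$ with $N:=3C+1$ and $M\geq1$. On $p=0$ we have
\[\cB v\leq(3C-N)(t+Mt^2)<0\qquad\text{for $t>0$.}\]
For $t\leq1/M$ we have $e^{Np}\cL v\geq2Ma^{11}-C'$, with $C'$ independent of $M$.
So we can fix $M$ and $\delta<\min\{\delta_0,1/M\}$ such that $\cL v\geq0$ in $R':=(0,\delta)\times(-\delta,0)$.

Hopf's lemma gives $W_t(0,-\delta)>0$. Hence there is $\e>0$ such that $Z:=W-\e v$ is non-negative on the sides $t=0$, $t=\delta$, and $p=-\delta$ of $R'$.
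If $Z$ were negative somewhere in $R'$, then by \cite[Theorem 9.1]{GT01} it would attain its negative minimum at a point $(t,0)$ with $0<t<\delta$.
There $Z_t=0$ and $Z_p\leq0$, so that $\cB Z<0$. This contradicts $\cB Z=\cB W-\e\cB v>0$.
Thus $W\geq\e v$ in $R'$ and $W_t(0,0)\geq\e$.
\end{proof}

\paragraph{\bf Moving planes}
For $\lambda\in[0,\theta_+)$ and $X=(\theta,P)$ we set
\[
X^\lambda:=(2\lambda-\theta,P),\qquad u^\lambda(X):=u(X^\lambda),\qquad w_\lambda:=u-u^\lambda,\qquad D_\lambda:=D\cap\{\theta>\lambda\}.
\]
The level curves of $u^\lambda$ are described by functions $\Pi^\lambda$ or $\Theta^\lambda$, which again satisfy the relations of Lemma \ref{L:6}.

\begin{lemma}\label{L:8}
Let $\lambda\in(0,\theta_+)$ and assume that $w_\lambda\geq0$ in $\ov{D_\lambda}$. Then
\begin{itemize}
\item[$(i)$] $w_\lambda>0$ in $\ov D\cap\{\theta>\lambda\}$;
\item[$(ii)$] $u_\theta>0$ on $\ov D\cap\{\theta=\lambda\}$.
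\end{itemize}
\end{lemma}

\begin{proof}
Since $u<0$ exactly in $D$, the hypothesis implies that the reflection of $D_\lambda$ lies in $D$. Note also that $\ov{D_\lambda}\cap I=\emptyset$.

\emph{Step 1: interior points.}
Let $w_\lambda(X)=0$ with $X\in D_\lambda$. Then $p_0<u(X^\lambda)<0$, so $X^\lambda\in D\setminus I$, and $\nabla u^\lambda(X)=\nabla u(X)\neq0$.
Hence either $\Pi^\lambda-\Pi$ or $\Theta^\lambda-\Theta$ is defined locally, does not change sign, and has an interior zero.
By the strong maximum principle, $w_\lambda=0$ near $X$. As $D_\lambda$ is connected, $w_\lambda\equiv0$ in $D_\lambda$.

The reflection of $D_\lambda$ is then open and relatively closed in the connected set $D\cap\{\theta<\lambda\}$, so the two sets coincide.
In particular the reflection contains $I$, and $u$ takes the value $p_0$ in $D_\lambda$. This contradicts Lemma \ref{L:5}. Therefore $w_\lambda>0$ in $D_\lambda$.

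\emph{Step 2: points of $\Sigma$ with $P\neq0$.}
Suppose that $w_\lambda(X)=0$ at $X=(\theta_1,P_1)\in\Sigma$, where $\theta_1>\lambda$ and $P_1\neq0$. Then $X^\lambda\in\Sigma$, and $u_P$ has the sign of $P_1$ at both $X$ and $X^\lambda$.
Near $(\theta_1,0)$ the function $W:=\operatorname{sign}(P_1)(\Pi^\lambda-\Pi)$ is positive for $p<0$, by Step 1, and it vanishes at $(\theta_1,0)$.
Hence $W_\theta=0$ at this point, and the boundary condition in \eqref{Pi} gives $W_p=0$. This contradicts Hopf's lemma.

\emph{Step 3: the point $X=(\theta_+,0)$.}
If $w_\lambda(X)=0$, then $X^\lambda=(\theta_-,0)$. Both $u_\theta$ and $u^\lambda_\theta$ are positive at $X$.
Near $(0,0)$ the function $W:=\Theta^\lambda-\Theta$ is positive for $p<0$, and $W(0,0)=0$.
Hence $\Theta^\lambda_{PP}\geq\Theta_{PP}$ at $(0,0)$, while Hopf's lemma gives $0<\Theta^\lambda_p<\Theta_p$ there.
By \eqref{tip} the latter inequality implies $\Theta^\lambda_{PP}<\Theta_{PP}$, a contradiction. This proves $(i)$.

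\emph{Step 4: the line $\theta=\lambda$.}
The hypothesis gives $u_\theta\geq0$ on $\ov D\cap\{\theta=\lambda\}$. Suppose that $u_\theta=0$ at a point $X$ of this segment.
Then $u_P(X)\neq0$, and near $(\lambda,u(X))$ we may consider
\[W(\theta,p):=\operatorname{sign}(u_P(X))\big(\Pi(2\lambda-\theta,p)-\Pi(\theta,p)\big).\]
This function vanishes for $\theta=\lambda$, it is positive for $\theta>\lambda$ by $(i)$, and $W_\theta(\lambda,u(X))=0$.
If $X\in D$, this contradicts Hopf's lemma.
If $X\in\Sigma$, we subtract the boundary conditions in \eqref{Pi} and obtain $W_p=bW_\theta+b'W$ on $p=0$, with $b'$ bounded and
\[b=\frac{\Pi}{\sigma V^3}\big(\Pi_\theta(\theta,0)-\Pi_\theta(2\lambda-\theta,0)\big)=O(\theta-\lambda).\]
Now Lemma \ref{L:7} gives a contradiction. This proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Since $u_\theta(\theta_+,0)>0$, the extended function $u$ is non-decreasing in $\theta$ on a half-plane $\theta\geq\theta_+-2\delta$. Hence $w_\lambda\geq0$ in $\ov{D_\lambda}$ for all $\lambda$ close to $\theta_+$.
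Let $\lambda_*\geq0$ be the smallest number such that this inequality holds for all $\lambda\in(\lambda_*,\theta_+)$. By continuity it holds for $\lambda=\lambda_*$.

Assume that $\lambda_*>0$. By Lemma \ref{L:8} $(ii)$, $u$ is non-decreasing in $\theta$ on a strip $|\theta-\lambda_*|\leq2\delta$, with a new $\delta>0$.
For $\lambda\in(\lambda_*-\delta/2,\lambda_*)$ this gives $w_\lambda\geq0$ when $\lambda\leq\theta\leq\lambda_*+\delta$.
By Lemma \ref{L:8} $(i)$, $w_{\lambda_*}$ is positive on the compact set $\ov D\cap\{\theta\geq\lambda_*+\delta\}$, and so is $w_\lambda$ for $\lambda$ close to $\lambda_*$.
This contradicts the choice of $\lambda_*$.

Thus $\lambda_*=0$, and $u(\theta,P)\geq u(-\theta,P)$ for all $\theta\geq0$.
The function $h(-q,p)$ is also a single-crested solution, and the function associated with it is $u(-\theta,P)$. Therefore the opposite inequality holds as well, and $u$ is even in $\theta$.
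In particular, $P_+$ is even.

Let $s$ be arclength along the surface, measured from the crest. Near $s=0$ both $\theta(s)$ and $-\theta(-s)$ solve $\sigma\theta'=-P_+(\theta)$ with $\theta(0)=0$.
They coincide near $s=0$ and, being real-analytic, everywhere. So the profile is even.
The function $h(q,p)-h(-q,p)$ then vanishes on $\p\0$ and solves an equation of the form \eqref{lin} with $b^0=0$. By the maximum principle it vanishes identically.

Finally, Lemma \ref{L:8} $(ii)$ applies to every $\lambda\in(0,\theta_+)$ and shows that $P_+'<0<P_-'$ on this interval.
Hence $P=-\sigma\theta_s$ increases strictly along the surface from the trough to the crest.
\end{proof}

\section{Bifurcation of asymmetric capillary-gravity waves}\label{Sec:6}

We now fix $g,\sigma,d>0$. We describe a laminar flow of depth $d$ by the square $\rho(r)>0$ of its velocity at the height $r\in[0,d]$.
For smooth $\rho$ we set
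\begin{equation}\label{data}
p(r):=-\int_r^d\sqrt\rho,\qquad p_0:=p(0),\qquad\gamma(p(r)):=-(\sqrt\rho\,)'(r),\qquad Q:=\rho(d)+2gd.
\end{equation}
Then $2\Gamma(p(r))=\rho(d)-\rho(r)$, and $\gamma$ is real-analytic if $\rho$ is.
The substitution $h(q,p(r))=r+w(q,r)$, with $w(\cdot,0)=0$ and $w_r>-1$, turns \eqref{PB} into $\cE(w)=0$, where
\[
\cE(w):=\Big(-\Big(\frac{\rho w_q}{1+w_r}\Big)_q-Z_r,\ \Big[Z-gw+\frac{\sigma w_{qq}}{(1+w_q^2)^{3/2}}\Big]_{r=d}\Big),\qquad Z:=\frac\rho2\Big(1-\frac{1+w_q^2}{(1+w_r)^2}\Big).
\]
The two components of $\cE$ are the interior and the boundary part of the first variation of
\[
J(w):=\frac1{2\pi}\int_\s\Big(\int_0^d\rho\,\frac{w_q^2+w_r^2}{2(1+w_r)}\,dr-\Big[\frac g2w^2+\sigma\big(\sqrt{1+w_q^2}-1\big)\Big]_{r=d}\Big)dq.
\]

The following quantities are defined for every measurable $\rho$ with positive upper and lower bounds.
Let $H:=\{\chi\in H^1((0,d)):\chi(0)=0\}$ and, for $\mu\geq0$,
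\[\Lambda(\mu):=\min\Big\{\int_0^d\rho(\chi'^2+\mu\chi^2)\,dr:\ \chi\in H,\ \chi(d)=1\Big\}-g-\sigma\mu.\]
The function $\Lambda$ is concave, being a minimum of affine functions.
For $\mu=k^2$ we denote the minimizer by $\phi_k$. It is increasing and satisfies
\[(\rho\phi_k')'=k^2\rho\phi_k,\qquad(\rho\phi_k')(d)=\Lambda(k^2)+g+\sigma k^2.\]
We endow $H$ with the norm $\|\chi\|^2:=\int_0^d\rho(\chi'^2+4\chi^2)\,dr$, and let $L:H\to H^*$ be the symmetric operator of the quadratic form $\|\chi\|^2-(g+4\sigma)\chi(d)^2$. If $\Lambda(4)>0$, then
\begin{equation}\label{coer}
(L\chi)(\chi)\geq\frac{\Lambda(4)}{\Lambda(4)+g+4\sigma}\|\chi\|^2,
\end{equation}
and $L$ is invertible. In this case we define $A,B\in H^*$ and a number $c(\rho)$ by
\begin{equation}\label{ABc}
\begin{aligned}
A(\chi)&:=-\frac12\int_0^d\rho\big(3\phi_1'^2\chi'-\phi_1^2\chi'+4\phi_1\phi_1'\chi\big)dr,\\
B(\chi)&:=-\int_0^d\rho\big(3\phi_1'\phi_3'\chi'+3\phi_1\phi_3\chi'+6\phi_1'\phi_3\chi-2\phi_1\phi_3'\chi\big)dr,\\
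c(\rho)&:=\int_0^d\rho\big(2\phi_1'^3\phi_3'+3\phi_1\phi_3\phi_1'^2-\phi_1^2\phi_1'\phi_3'\big)dr-\frac{3\sigma}2-A(L^{-1}B).
\end{aligned}
\end{equation}

\begin{defn}\label{D:adm}
Let $\cT\subset\R^3$ be a product of three compact intervals. A family $(\rho_t)_{t\in\cT}$ is {\em admissible} if
\begin{itemize}
\item[$(i)$] $\Lambda(0)<0$, $\Lambda(4)>0$, and $\Lambda(16)<0$ for all $t\in\cT$;
\item[$(ii)$] $\Lambda(1)$ is positive on one and negative on the other face of $\cT$ on which $t_1$ is constant, and the same holds for $\Lambda(9)$ and $t_2$, and for $c(\rho_t)$ and $t_3$.
\end{itemize}
\end{defn}

By concavity, $(i)$ implies that $\Lambda(k^2)\neq0$ for all integers $k\geq0$ other than $1$ and $3$.
\smallskip

\paragraph{\bf The reduced functional}
We first show that an admissible family produces the waves we are looking for.

\begin{prop}\label{P:2}
Let $(\rho_t)_{t\in\cT}$ be admissible and smooth in $(t,r)$, and let $\beta>0$ and $\sin\vartheta\neq0$.
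For every sufficiently small $\e>0$ there are $t\in\cT$ and a solution of $\cE(w)=0$, with $\rho=\rho_t$, such that
\begin{equation}\label{exp}
w=\e\big(\phi_1(r)\cos q+\beta\phi_3(r)\cos(3q+\vartheta)\big)+O(\e^2)\qquad\text{in $C^3(\s\times[0,d])$.}
\end{equation}
The Fourier coefficients of $w(\cdot,d)$ of order $1$ and $3$ are exactly $\e/2$ and $\e\beta e^{i\vartheta}/2$.
\end{prop}

\begin{proof}
Fix $\alpha\in(0,1)$. The operator $\cE$ maps a neighborhood of $0$ in $\{w\in C^{3+\alpha}(\s\times[0,d]):w(\cdot,0)=0\}$ smoothly into $C^{1+\alpha}(\s\times[0,d])\times C^{1+\alpha}(\s)$. Its derivative at $0$ is
\[w\mapsto\big(-\operatorname{div}(\rho\nabla w),\ [\rho w_r-gw+\sigma w_{qq}]_{r=d}\big).\]
This is a compact perturbation of $w\mapsto(-\operatorname{div}(\rho\nabla w),-\sigma(1-\p_q^2)w(\cdot,d))$.
Inverting $1-\p_q^2$, as in \cite{MM14}, and solving a Dirichlet problem, we see that the latter operator is an isomorphism. So the derivative is Fredholm of index zero.

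Let $E$ be the real span of $\cos q$, $\sin q$, $\cos3q$, $\sin3q$, and denote by $\hat w_k$ the Fourier coefficients of $w(\cdot,d)$.
Given $z=(z_1,z_3)\in\C^2$, we look for $w$ and $\varpi\in E$ with
\begin{equation}\label{bord}
\cE(w)=(0,\varpi),\qquad\hat w_1=z_1,\qquad\hat w_3=z_3.
\end{equation}
The linearization of \eqref{bord} at the origin is again Fredholm of index zero.
If $(w,\varpi)$ lies in its kernel, then the $k$-th Fourier coefficient of $w$ is $\hat w_k\phi_{|k|}$. We have $\hat w_k=0$ for $|k|\in\{1,3\}$, and $\Lambda(k^2)\hat w_k=0$ for all other $k$. So the kernel is trivial.
By the implicit function theorem and the compactness of $\cT$, problem \eqref{bord} has a unique small solution for all small $z$ and all $t\in\cT$, and this solution is smooth in $(z,t)$.

Put $f(z,t):=J(w(z,t))$. The derivative of $f$ with respect to $z$ is obtained by pairing $\varpi$ with the variation of $w(\cdot,d)$. Hence $\varpi=0$ at every critical point of $f(\cdot,t)$.
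By uniqueness and translation invariance,
\begin{equation}\label{inv}
f(e^{i\xi}z_1,e^{3i\xi}z_3,t)=f(z_1,z_3,t)\qquad\text{for all $\xi\in\R$.}
\end{equation}
In particular, $f$ is even in $z$.

We next compute the Taylor polynomial of $f$ of degree four.
Write $J=J_2+J_3+J_4+\dots$ and $w=w^{(1)}+w^{(2)}+\dots$ as sums of homogeneous terms in $w$ and $z$, respectively. Then
\begin{gather*}
J_3(w)=-\frac1{4\pi}\iint\rho|\nabla w|^2w_r,\qquad J_4(w)=\frac1{4\pi}\iint\rho|\nabla w|^2w_r^2+\frac\sigma{16\pi}\int_\s w_q^4(q,d)\,dq,\\
w^{(1)}=z_1\phi_1e^{iq}+z_3\phi_3e^{3iq}+\text{c.c.},
\end{gather*}
where c.c. stands for the complex conjugate.
The quadratic part of $f$ is $\Lambda(1)|z_1|^2+\Lambda(9)|z_3|^2$.
The form $J_2'(w^{(1)})$ annihilates all functions with $\hat w_1=\hat w_3=0$, in particular $w^{(j)}$ for $j\geq2$. So the quartic part of $f$ is
\[J_4(w^{(1)})+J_3'(w^{(1)})w^{(2)}+J_2(w^{(2)}).\]
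The coefficient of $z_1^3\bar z_3$ in $J_4(w^{(1)})$ is the sum of the first two terms in the definition of $c(\rho)$.

The function $w^{(2)}$ contains only the Fourier modes $0,\pm2,\pm4,\pm6$ and satisfies $J_2'(w^{(2)})+J_3'(w^{(1)})=0$.
The modes $0$, $\pm4$, and $\pm6$ contribute only terms depending on $|z_1|^2$ and $|z_3|^2$.
For the mode $2$ and complex-valued $v$, a direct computation gives
\[J_2(ve^{2iq}+\text{c.c.})=(Lv)(\bar v),\qquad J_3'(w^{(1)})[ve^{2iq}+\text{c.c.}]=\ell(\bar v)+\text{c.c.},\]
where $\ell:=z_1^2A+\bar z_1z_3B$ and all operators are extended complex-linearly.
Hence $v=-L^{-1}\ell$, and this mode contributes $-\ell(L^{-1}\bar\ell)$. Altogether,
\begin{equation}\label{f}
f=\Lambda(1)|z_1|^2+\Lambda(9)|z_3|^2+R_t(|z_1|^2,|z_3|^2)+2c(\rho_t)\re(z_1^3\bar z_3)+O(|z|^6),
\end{equation}
where $R_t$ is a quadratic form. The gradient of the remainder is $O(|z|^5)$, uniformly in $t$.

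We use $|z_1|$, $|z_3|$, and $\vartheta=\arg z_3$ as coordinates on the set where $z_1>0$ and $z_3\neq0$. At $z=(\e/2,\e\beta e^{i\vartheta}/2)$ formula \eqref{f} gives
\[
\frac1\e\frac{\p f}{\p|z_1|}=\Lambda(1)+O(\e^2),\qquad\frac1\e\frac{\p f}{\p|z_3|}=\beta\Lambda(9)+O(\e^2),\qquad\frac1{\e^4}\frac{\p f}{\p\vartheta}=-\frac{\beta\sin\vartheta}8\,c(\rho_t)+O(\e^2).
\]
For small $\e$ these three continuous functions of $t$ have opposite signs on the respective pairs of faces of $\cT$. By the Poincar\'e--Miranda theorem they have a common zero $t\in\cT$.
The derivative of $f$ in the remaining direction vanishes by \eqref{inv}. Thus $z$ is a critical point of $f(\cdot,t)$, and $w(z,t)$ is the desired solution.
\end{proof}

\paragraph{\bf A family of layered currents}
It remains to find an admissible family.
Ehrnstr\"om, Holden, and Raynaud \cite{EHR09} designed currents with prescribed linear resonances by means of inverse spectral theory. Here we must also control the nonlinear coefficient $c(\rho)$.
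The guiding idea is that a thin slow layer acts like a spring and a thin fast layer like a stretched string.
If one spring is much thinner than the other layers, then its nonlinearity determines the sign of $c(\rho)$.

\begin{prop}\label{P:3}
There is an admissible family $(\rho_t)_{t\in\cT}$ that is smooth in $(t,r)$ and real-analytic in $r$.
\end{prop}

\begin{proof}
\emph{Step 1: the parameters.}
For $t=(\mu_1,\mu_3,b)$, with $\mu_1$ close to $1$, $\mu_3$ close to $9$, and $b>0$, we set
\[
K_2:=g+\sigma(b+\mu_1+\mu_3),\qquad T:=\frac{K_2^2}{\sigma(b+\mu_1)(b+\mu_3)},\qquad K_1:=bT-K_2=\frac{T(bg-\sigma\mu_1\mu_3)}{K_2},
\]
and
\[G:=\frac{b+\mu_1+\mu_3-4}{T(4-\mu_1)(\mu_3-4)}.\]
For $\mu_1=1$ and $\mu_3=9$ we have
\[K_1G=\frac{(b+6)(bg-9\sigma)}{15\,(g+\sigma(b+10))}.\]
This expression tends to $0$ as $b\searrow9\sigma/g$ and to $\infty$ as $b\to\infty$.
So we can choose $9\sigma/g<b_-<b_+$ and then $\kappa\in(0,1)$ such that, on
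\[\cT:=[1-\kappa,1+\kappa]\times[9-\kappa,9+\kappa]\times[b_-,b_+],\]
we have $K_1>0$ and
\begin{equation}\label{sign}
K_1G<\frac49\quad\text{for $b=b_-$},\qquad K_1G>\frac49\quad\text{for $b=b_+$.}
\end{equation}

\emph{Step 2: the linear problem.}
For small $\delta>0$ let $r_2:=d-\delta$, $r_1:=r_2-\delta$, $r_0:=r_1-\delta^2$, and
\[
\rho_t:=\begin{cases}
1/\delta&\text{on $(0,r_0)$},\\
K_1\delta^2&\text{on $(r_0,r_1)$},\\
T/\delta&\text{on $(r_1,r_2)$},\\
K_2\delta&\text{on $(r_2,d)$}.
\end{cases}
\]
All limits in Steps 2 and 3 refer to $\delta\to0$ and are uniform in $t\in\cT$.
Across a layer of thickness $l$ on which $\rho$ is constant, the vector $(\phi,\rho\phi')$ of a solution of $(\rho\phi')'=k^2\rho\phi$ is multiplied by
\[\begin{pmatrix}\cosh kl&(k\rho)^{-1}\sinh kl\\ k\rho\sinh kl&\cosh kl\end{pmatrix},\]
with the obvious meaning for $k=0$.
For fixed $\mu=k^2$, the matrices of the three thin layers converge to
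\begin{equation}\label{mat}
\begin{pmatrix}1&1/K_1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\T\mu&1\end{pmatrix},\qquad\begin{pmatrix}1&1/K_2\\0&1\end{pmatrix}.
\end{equation}
If $\phi(0)=0$, then $\phi/(\rho\phi')=O(\delta)$ at $r_0$. Multiplying the matrices and using $K_1+K_2=bT$, we find
\begin{gather}
\Lambda(\mu)\to K_2-\frac{K_2^2}{T(\mu+b)}-g-\sigma\mu=-\sigma\frac{(\mu-\mu_1)(\mu-\mu_3)}{\mu+b},\label{Lam}\\
\phi_k(r_0)\to0,\qquad\phi_k(r_1)\to U_k:=\frac{K_2}{T(k^2+b)}>0.\label{Uk}
\end{gather}
By \eqref{Lam}, all the conditions on $\Lambda$ in Definition \ref{D:adm} hold for small $\delta$. Moreover, \eqref{coer} shows that $L^{-1}:H^*\to H$ is bounded uniformly in $\delta$.

Let $e\in H^*$ be the evaluation at $r_1$. Its norm is bounded, since $\int_0^d\rho^{-1}dr\leq C$.
The function $v:=L^{-1}e$ solves $(\rho v')'=4\rho v$ for $r\neq r_1$, and
\[v(0)=0,\qquad(\rho v')(d)=(g+4\sigma)v(d),\qquad(\rho v')(r_1-)-(\rho v')(r_1+)=1.\]
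Applying \eqref{mat} upwards from the bed and downwards from the surface, we obtain
\begin{equation}\label{G}
\frac1{e(L^{-1}e)}=\frac1{v(r_1)}\to K_1+K_2+4T-\frac{K_2^2}{K_2-g-4\sigma}=\frac1G.
\end{equation}

\emph{Step 3: the coefficient $c$.}
For $k\in\{1,3\}$ the functions $\phi_k$ and $\rho\phi_k'$ are increasing. Together with \eqref{Lam} this gives
\[0\leq\phi_k\leq1,\qquad0\leq\rho\phi_k'\leq C,\qquad\int_0^d\rho(\phi_k'^2+\phi_k^2)\,dr\leq C,\]
with $C$ independent of $\delta$.
Consider the three integrals in \eqref{ABc}. By the Cauchy--Schwarz inequality, all terms but the first one in each integrand contribute $O(1)\|\chi\|$ to $A(\chi)$ and $B(\chi)$, and $O(1)$ to the integral in $c(\rho)$.
The integral of $\rho^{-3}$ over the complement of $(r_0,r_1)$ is $O(\delta^{-2})$. Hence the first terms, integrated over this complement, contribute $O(\delta^{-1})\|\chi\|$ and $O(\delta^{-2})$, respectively.

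On $(r_0,r_1)$ the function $\rho\phi_k'$ varies only by $O(\delta^4)$. Therefore \eqref{Uk} yields $\delta^2\phi_k'\to U_k$ uniformly on this layer.
Moreover, $\int_{r_0}^{r_1}|\chi'|\,dr\leq C\|\chi\|$ and $|\chi(r_0)|\leq\sqrt{\delta d}\,\|\chi\|$. We conclude that
\[\delta^2A=-\frac32K_1U_1^2\,e+o(1),\qquad\delta^2B=-3K_1U_1U_3\,e+o(1)\]
in the norm of $H^*$, and that $\delta^4$ times the integral in $c(\rho)$ tends to $2K_1U_1^3U_3$. In view of \eqref{G},
\[\delta^4c(\rho_t)\to K_1U_1^3U_3\Big(2-\frac92K_1G\Big).\]
By \eqref{sign}, the family $(\rho_t)$ is admissible for small $\delta$. We fix such a $\delta$.

\emph{Step 4: smoothing.}
We extend $\rho_t$ to $\R$ by its values on the two outer layers and convolve it with a Gaussian of small variance.
The resulting functions are smooth in $(t,r)$ and real-analytic in $r$. They have the same upper and lower bounds as $\rho_t$, and they converge to $\rho_t$ in $L_1((0,d))$, uniformly in $t$, as the variance tends to zero.

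It suffices to check that $\Lambda(k^2)$ and $c$ are continuous along sequences $\rho_n\to\rho$ in $L_1$ with uniform positive bounds, where $\Lambda(4)>0$ for $\rho$.
The vectors $(\phi_k,\rho_n\phi_k')$ solve first-order systems whose coefficients converge in $L_1$, so they converge uniformly.
Hence $\Lambda(k^2)$ and the integral in $c$ converge, and $A_n\to A$, $B_n\to B$ in $H^*$.
For $v:=L^{-1}B$ we have
\[L_n(L_n^{-1}B_n-v)=B_n-B+(L-L_n)v\to0\qquad\text{in $H^*$}\]
by dominated convergence, and \eqref{coer} gives $L_n^{-1}B_n\to v$ in $H$. Thus $c(\rho_n)\to c(\rho)$.
Since admissibility consists of finitely many strict inequalities on compact sets, the smoothed family is admissible if the variance is small.
\end{proof}

\begin{rem}
The condition $K_1>0$ means $bg>\sigma\mu_1\mu_3$. It can be met for every $g>0$ but not for $g=0$, in agreement with Theorem \ref{MT1}.
\end{rem}

Our second main result now follows quickly.

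\begin{proof}[Proof of Theorem \ref{MT2}]
We apply Proposition \ref{P:2} to the family of Proposition \ref{P:3}, and define $p_0$, $\gamma$, and $Q$ by \eqref{data}.
For small $\e$ we have $w_r>-1$, so $h$ is a classical solution of \eqref{PB}. Claim $(i)$ follows from \eqref{exp}.

If the profile were even about $q=q_0$, then $\hat w_1e^{iq_0}$ and $\hat w_3e^{3iq_0}$ would both be real. This would force $\sin\vartheta=0$. Hence $(iii)$ holds.

To prove $(ii)$, note that $(\rho(\phi_3'\phi_1-\phi_1'\phi_3))'=8\rho\phi_1\phi_3\geq0$. Thus $\phi_3/\phi_1$ is increasing, and $0<\phi_3/\phi_1\leq1$ on $(0,d]$.
The remainder in \eqref{exp} vanishes for $r=0$, and $\phi_1(r)/r$ is bounded below uniformly in $t$. Therefore
\[\frac{w(q,r)}{\e\phi_1(r)}=F(q)+O(\e)\quad\text{in $C^2(\s)$},\qquad F(q):=\cos q+\beta\frac{\phi_3(r)}{\phi_1(r)}\cos(3q+\vartheta),\]
uniformly in $r\in(0,d]$.
Where $|\sin q|\geq1/3$, the derivative $F'$ has the sign of $-\sin q$ and $|F'|\geq1/30$.
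On the two remaining arcs $|F''|\geq(\sqrt8/3)-(9/10)>0$.
For small $\e$, each function $w(\cdot,r)$ with $r>0$ therefore has exactly one critical point on each of these two arcs and no others, and both are nondegenerate.
\end{proof}

\end{document}
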